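# Singular Soergel bimodules for arbitrary parabolic subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Williamson's classification and categorification theorems for singular Soergel bimodules from finite to arbitrary standard parabolic subgroups. Over the real numbers we prove the analogue of Soergel's conjecture and the relative hard Lefschetz theorem in the enlarged 2-category. It follows that Deodhar's spherical parabolic Kazhdan–Lusztig polynomials have nonnegative coefficients for every Coxeter system and every standard parabolic subgroup, and that the structure constants of the Schur algebroid are unimodal.

## 1. Introduction

### 1.1. Previous results

Let $(W,S)$ be a Coxeter system with $S$ finite. A subset $I\subset S$ is *finitary* if $W_I$ is finite. Williamson [W] constructed a 2-category whose objects are the finitary subsets. He classified its indecomposable 1-morphisms by double cosets and proved that it categorifies the Schur algebroid. The strongest later results that we know are these.

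- Abe [A2] extended Williamson's theorems to realizations that need not be faithful, again for finitary subsets.
- Elias and Williamson [EW1] proved Soergel's conjecture. With [W], this gives the characters of the indecomposable objects over $\mathbb R$ for finitary subsets.
- Patimo [P] proved hard Lefschetz and the Hodge–Riemann relations for one-sided singular Soergel modules attached to a finitary subset.
- Elias and Williamson [EW2] proved relative hard Lefschetz for nonsingular Soergel bimodules.

Lanini's categorification of the spherical module [La] also assumes that the parabolic subgroup is finite.

For arbitrary parabolic subgroups, Libedinsky and Williamson [LW] proved positivity of the *antispherical* Kazhdan–Lusztig polynomials, and Xie and Zhou [XZ] proved positivity for the hybrid basis of the Hecke algebra. The *spherical* polynomials are ordinary Kazhdan–Lusztig polynomials when the parabolic subgroup is finite, and geometric methods are available for Kac–Moody Weyl groups [D2, KT]. Their positivity in general is left open in [LW, §1.1].

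We remove the finitary hypothesis by replacing the invariant ring of $W_I$ with its nil-Hecke algebra [KK]. The two are Morita equivalent when $W_I$ is finite.

### 1.2. Definitions

Let $T$ be the set of reflections and $k$ a field of characteristic different from $2$. Let $V$ be a finite-dimensional faithful representation of $W$ in which each $t\in T$ acts by $\lambda\mapsto\lambda-\alpha_t^\vee(\lambda)\alpha_t$, with the roots $\alpha_t$ pairwise nonproportional. The dual of a reflection faithful representation has these properties.

Put $R=\operatorname{Sym}V$, with $V$ in degree $2$, and $Q=R[\alpha_t^{-1}:t\in T]$. The *nil-Hecke algebra* $N_I\subset Q\rtimes W$ is generated by $R$ and the elements $\partial_s=\alpha_s^{-1}(1-s)$ for $s\in I$. It contains $W_I$.

**Definition.** For all $I,J\subset S$, let ${}^I\mathcal S^J$ be the smallest family of full subcategories of graded $(N_I,N_J)$-bimodules that is closed under isomorphisms, shifts, finite sums, summands and tensor products, and contains the following generators:

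1. $N_J\in{}^I\mathcal S^J$ whenever $I\subset J$;
2. $N_J\in{}^J\mathcal S^I$ whenever $I\subset J$ and $[W_J:W_I]<\infty$.

Write $I=I_\infty\sqcup I_f$, where $I_\infty$ is the union of the irreducible components that generate infinite groups. For finitary $K$ put $R^K=R^{W_K}$ and
$$\Delta_K=\prod_{t\in T\cap W_K}\alpha_t,\qquad \partial_K=\Delta_K^{-1}\sum_{w\in W_K}(-1)^{\ell(w)}w .$$
Call $I$ *admissible* if $R$ has homogeneous bases $(f_i)$ and $(g_i)$ over $R^{I_f}$ such that $\partial_{I_f}(f_ig_j)=\delta_{ij}$ and $W_{I_\infty}$ fixes every $g_i$.

We assume throughout that finitary subsets are admissible. This is the usual Frobenius hypothesis, and it holds in the setting of [W]. **In characteristic $0$ every subset is admissible** (see §2).

Let $\mathcal H$ be the Hecke algebra over $\mathbb Z[v^{\pm1}]$, with $(h_s+v)(h_s-v^{-1})=0$, and put $b_s=h_s+v$. Identify $X_J=W/W_J$ with the set of minimal coset representatives, with their length and Bruhat order. For $x\in X_J$, the symbol $wx$ refers to the action on cosets, and $e$ is the trivial coset.

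The *spherical module* is $\mathcal H^J=\mathcal H\otimes_{\mathcal H_J}\mathbb Z[v^{\pm1}]$, where $h_s$ acts by $v^{-1}$ for $s\in J$. It has the basis $m_x=h_x\otimes1$, $x\in X_J$, and
$$b_sm_x=\begin{cases}m_{sx}+vm_x& sx>x,\\ m_{sx}+v^{-1}m_x& sx<x,\\ (v+v^{-1})m_x& sx=x.\end{cases}\tag{1.1}$$
Deodhar's basis [D2] consists of the unique bar-invariant elements $c_x=\sum_{y\le x}m_{y,x}m_y$ with $m_{x,x}=1$ and $m_{y,x}\in v\mathbb Z[v]$ for $y<x$.

The *Schur algebroid*, now with all subsets of $S$ as objects, has the morphism spaces
$${}^I\mathcal H^J=\operatorname{Hom}_{\mathcal H}(\mathcal H^I,\mathcal H^J)=\{m\in\mathcal H^J: h_sm=v^{-1}m\text{ for all }s\in I\}.$$
Composition is given by $(hm_e)*m'=hm'$.

Call $x\in X_J$ *$I$-maximal* if $sx\le x$ for all $s\in I$. These elements parametrize the finite $W_I$-orbits on $W/W_J$. For finitary $I$ they therefore parametrize all double cosets.

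### 1.3. Results

A character $\operatorname{ch}M\in\mathcal H^J$ is defined for $M\in{}^I\mathcal S^J$ in §4. Throughout, $\operatorname{Hom}=\bigoplus_i\operatorname{Hom}^i$ includes morphisms of all degrees, while isomorphisms and direct sum decompositions have degree $0$.

**Theorem A.** *Let $I$ be admissible and $J$ arbitrary.*

1. *The category ${}^I\mathcal S^J$ is Krull–Schmidt. For each $I$-maximal $x\in X_J$ it has an indecomposable object ${}^IB_x^J$, unique up to isomorphism, with character in $m_x+\sum_{y<x}\mathbb N[v^{\pm1}]m_y$. This character is bar-invariant. Every indecomposable object is a shift of exactly one ${}^IB^J_x$.*
2. *The character identifies the split Grothendieck group of ${}^I\mathcal S^J$ with ${}^I\mathcal H^J$. If $J$ is also admissible, then $\operatorname{ch}(M\otimes_{N_J}M')=\operatorname{ch}M*\operatorname{ch}M'$ for $M\in{}^I\mathcal S^J$ and $M'\in{}^J\mathcal S^K$.*
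3. *For $M,M'\in{}^I\mathcal S^J$, the module $\operatorname{Hom}(M,M')$ is free over $R^{W_I}$ of graded rank $(\overline{\operatorname{ch}M},\operatorname{ch}M')$, where $(m_x,m_y)=\delta_{xy}$.*

*On finitary subsets, $\mathcal S$ is equivalent to Williamson's 2-category.*

Let $V_{\mathbb R}$ be a real representation with linearly independent simple roots, linearly independent simple coroots, and $\alpha_s^\vee(\alpha_t)=-2\cos(\pi/m_{st})$. Call $\rho\in V_{\mathbb R}$ *$J$-ample* if $\alpha_s^\vee(\rho)$ is zero for $s\in J$ and positive for $s\in S\setminus J$.

**Theorem B.** *Let $V=V_{\mathbb R}$ and let $I,J,K\subset S$ be arbitrary.*

1. *We have $\operatorname{ch}{}^IB^J_x=c_x$.*
2. *Write ${}^IB_x^J\otimes_{N_J}{}^JB_y^K\cong\bigoplus_zH_z\otimes{}^IB_z^K$, with graded multiplicity spaces $H_z$. Multiplication by a $J$-ample $\rho$ between the two tensor factors induces an operator on each $H_z$ that satisfies hard Lefschetz and the Hodge–Riemann relations.*

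The induced operators and forms are defined in §5.

**Corollary C.** *For arbitrary subsets of $S$:*

1. *The spherical polynomials $m_{y,x}$ have nonnegative coefficients. Equivalently, so do Deodhar's polynomials $P^{J,-1}_{y,x}(q)$.*
2. *The structure constants of the Schur algebroid in the bases $(c_x)$ are sums of quantum integers $[n]=v^{1-n}+v^{3-n}+\dots+v^{n-1}$.*
3. *If $x\in X_J$ and $a_i=\#\{y\in X_J:y\le x,\ \ell(y)=i\}$, then $a_i\le a_j$ for $i\le j\le\ell(x)-i$.*

Part (2) strengthens [EW2] even for finite $W$. There the structure constants are those of $\mathcal H$ *divided* by the balanced Poincaré polynomial of $W_J$. Part (3) extends a theorem of Björner and Ekedahl [BE] for crystallographic groups.

Section 3 adapts Soergel's method [S], keeping the localization as part of the data as Fiebig [F] and Abe [A1] do. Section 5 follows the inductive strategy of [EW1, EW2], which comes from de Cataldo and Migliorini [dCM]. In place of Rouquier complexes we use a single recursively constructed map. We do not treat Abe's nonfaithful realizations.

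## 2. Combinatorial preliminaries

We use the following standard facts about $X=X_J$; see [BB].

- **(X1)** A $J$-ample $\rho$ has stabilizer $W_J$. The number $\alpha_s^\vee(x\rho)$ is positive, zero or negative according as $sx>x$, $sx=x$ or $sx<x$.
- **(X2)** For $t\in T$, the elements $x$ and $tx$ are comparable. Exactly $\ell(x)$ reflections satisfy $tx<x$. If $tx=t'x\ne x$, then $t=t'$. (For the last statement, $x\rho-tx\rho$ is a nonzero multiple of both roots in $V_{\mathbb R}$.)
- **(X3)** The map $x\mapsto\min(x,sx)$ preserves order. If $sx\le x$, then $\{y:y\le x\}$ is $s$-stable.

By (X3), an $I$-maximal element is the maximum of its $W_I$-orbit, and this orbit is finite. Conversely, a longest element of a finite orbit is $I$-maximal.

A proper standard parabolic subgroup of an infinite irreducible Coxeter group has infinite index [D1, §4]. Hence, for $I\subset J$, the index $[W_J:W_I]$ is finite exactly when $I_\infty=J_\infty$.

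For $A\subset S$, let $A^\perp$ be the set of $s\in S\setminus A$ that commute with every element of $A$.

**Lemma 2.1.** *If $x\in X_J$ is $I$-maximal and $A=I_\infty$, then $A\subset J$ and $x\in W_{A^\perp}$.*

*Proof.* The stabilizer in $W_I$ of the shortest element of $W_Ix$ is a standard parabolic subgroup, by Kilmoyer's theorem (see [W, §2]). It has finite index, so it contains the normal subgroup $W_A$ of $W_I$. Thus $W_A$ fixes $x$.

We deduce the conclusion from this last property by induction on $\ell(x)$. The case $x=e$ is clear. Otherwise choose $s$ with $sx<x$. Then $x$ is $(A\cup\{s\})$-maximal, so $(A\cup\{s\})_\infty$ fixes $x$ by the first paragraph. Hence $s\notin(A\cup\{s\})_\infty$, which means $s\in A^\perp$. Now $W_A$ fixes $sx$, and induction applies. ∎

**Lemma 2.2.** *The elements $c_x$ with $x$ $I$-maximal form a basis of ${}^I\mathcal H^J$.*

*Proof.* Fix $s$. The solutions of $b_sm=(v+v^{-1})m$ form a bar-stable submodule. It has a basis consisting of the $m_x+vm_{sx}$ for $sx<x$ and the $m_x$ for $sx=x$. The bar involution is unitriangular in this basis. The Kazhdan–Lusztig construction inside this submodule, together with uniqueness of $c_x$, shows that it contains $c_x$ whenever $sx\le x$.

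Conversely, an element $x$ that is maximal in the support of $m\in{}^I\mathcal H^J$ is $I$-maximal. Subtract a multiple of $c_x$ and repeat. ∎

Finally, if $s$ and $t$ are distinct commuting reflections, then $s\alpha_t-\alpha_t\in k\alpha_s\cap k\alpha_t=0$. So $W_{I_\infty}$ fixes the span $U$ of the roots of $W_{I_f}$ pointwise. In characteristic $0$ we have $V=U\oplus V^{W_{I_f}}$. Classical invariant theory of finite reflection groups then provides dual bases for $\partial_{I_f}$ inside $\operatorname{Sym}U$. Hence every $I$ is admissible.

## 3. The one-sided category

Fix any $J$ and write $X=X_J$. Our conventions are $P(1)^i=P^{i+1}$ and $\operatorname{grk}R(-i)=v^i$. For $t\in T$ put
$$R_{(t)}=R[\alpha_{t'}^{-1}:t'\ne t],\qquad P_{(t)}=R_{(t)}\otimes_RP.$$
The roots are pairwise coprime, so $P=\bigcap_tP_{(t)}$ for every free $R$-module $P$.

### 3.1. Objects and translation

An object of $\mathcal C_J$ is a graded free $R$-module $P$ of finite rank, together with a decomposition $Q\otimes_RP=\bigoplus_{x\in X}P^x$ into graded $Q$-modules. Let $\pi_x$ be the projectors. Morphisms are the $R$-linear maps that commute with all $\pi_x$.

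This category is Krull–Schmidt and has the duality $P^\vee=\operatorname{Hom}_R(P,R)$. The *support* of $P$ is $\{x:P^x\neq0\}$. We write $R_x$ for the module $R$ placed at $x$. For $Z\subset X$ put
$$\Gamma_ZP=P\cap\bigoplus_{x\in Z}P^x .$$

A *Soergel bimodule* is a summand of a finite sum of shifted tensor products of the bimodules $R\otimes_{R^s}R(1)$. Such a bimodule $B$ has a decomposition $Q\otimes_RB=\bigoplus_{w\in W}B^w$, where $bf=w(f)b$ on $B^w$. It acts on $\mathcal C_J$ by $P\mapsto B\otimes_RP$, with $B^w\otimes P^x$ placed at $wx$.

Put $\Theta_sP=R\otimes_{R^s}P(1)$. The functor $\Theta_s$ is self-adjoint, because $R^s\subset R$ is a Frobenius extension. The map $f\otimes p\mapsto(fp,s(f)p)$ becomes bijective after inverting $\alpha_s$, and gives
$$(\Theta_sP)^x=P^x\oplus{}^s(P^{sx}).\tag{3.1}$$
Here the left superscript means that the action of scalars is twisted by $s$.

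A *form* on $P$ is a perfect symmetric $R$-bilinear form of degree $0$ for which the $P^x$ are mutually orthogonal. It induces a form on $\Theta_sP$ by
$$\langle f\otimes p,f'\otimes p'\rangle=ff'\,\partial_s\langle p,p'\rangle .\tag{3.2}$$
The two summands in (3.1) are orthogonal for this form. Its restrictions to them are $\alpha_s^{-1}\langle\,,\rangle$ and $-\alpha_s^{-1}s\langle\,,\rangle$.

The *Bott–Samelson objects* are the objects $\Theta_{s_1}\cdots\Theta_{s_n}R_e$. They are self-dual by (3.2). Let $\mathcal P_J$ be the category of summands of finite sums of their shifts.

### 3.2. Flags

An *ordering* for $P$ is a list $x_1,\dots,x_n$ of a finite set containing the support of $P$, such that $x_i<x_j$ implies $i<j$. Call $P$ *flagged* if the following two conditions hold.

- **(L)** For all $t\in T$ and $x\in X$, the operators $\pi_x+\pi_{tx}$ and $\alpha_t\pi_x$ preserve $P_{(t)}$.
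- **(F)** For some ordering, all the modules $P_{[x_i]}:=\pi_{x_i}\Gamma_{\{x_1,\dots,x_i\}}P$ are graded free.

The $P_{[x_i]}$ are the subquotients of the filtration of $P$ by initial segments.

**Lemma 3.1.** *If $P$ is flagged, the submodules $P_{[x]}\subset P^x$ do not depend on the ordering.*

*Proof.* It suffices to exchange adjacent incomparable elements $x,y$. The corresponding two-step subquotient $E$ is free and satisfies (L). By (X2), $y\ne tx$ for all $t$. So $\pi_x$ preserves every $E_{(t)}$, and hence preserves $E$. Thus $E=\pi_xE\oplus\pi_yE$, which proves the claim. ∎

For flagged $P$ define
$$\operatorname{ch}P=\sum_xv^{\ell(x)}\operatorname{grk}(P_{[x]})\,m_x .$$
Summands of flagged objects are flagged. If $Z$ is an initial segment of an ordering, then $\Gamma_ZP$ and $P/\Gamma_ZP$ are flagged, and their characters add up to $\operatorname{ch}P$.

**Lemma 3.2.** *If $P$ is flagged, then so is $\Theta_sP$, and $\operatorname{ch}\Theta_sP=b_s\operatorname{ch}P$.*

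*Proof.* For $t\ne s$ we have $(\Theta_sP)_{(t)}=P_{(t)}\oplus{}^s(P_{(sts)})$, which gives (L) at $t$. We also have $(\Theta_sP)_{(s)}=R\otimes_{R^s}P_{(s)}(1)$. By (3.1), the operators $\pi_x+\pi_{sx}$ and $\alpha_s(\pi_x-\pi_{sx})$ on $\Theta_sP$ are induced by the same operators on $P$. This gives (L) at $s$.

By (X3), we can choose an ordering of an $s$-stable set in which each $s$-orbit is consecutive. Let $Z$ be an $s$-stable initial segment. The submodule $\Theta_s\Gamma_ZP$ of $\Theta_sP$ has free quotient and has the same localization as $\Gamma_Z\Theta_sP$. So the two are equal. Since $\Theta_s$ is exact, we may assume that $P$ is supported on a single $s$-orbit. If this orbit is a point, the claim follows from $\operatorname{grk}\Theta_sP=(v+v^{-1})\operatorname{grk}P$.

Suppose the orbit is $\{x<y\}$. By (X2), $s$ is the only reflection taking $x$ to $y$. So (L) shows that $\alpha_s\pi_x$ preserves $P$. Therefore
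$$f\star p=f\pi_yp+s(f)\pi_xp$$
defines a second $R$-module structure on $P$. It is an extension of $P_{[y]}$ by ${}^sP_{[x]}$, so it is free.

The projection of $\Theta_sP$ to its $y$-component is $f\otimes p\mapsto f\star p$. Hence $(\Theta_sP)_{[y]}$ is free of graded rank $v^{-1}\operatorname{grk}P$. The kernel $(\Theta_sP)_{[x]}$ is then free of graded rank $v\operatorname{grk}P$. This agrees with (1.1). ∎

In particular, all objects of $\mathcal P_J$ are flagged.

**Theorem 3.3.**

1. *For each $x\in X$ there is a unique indecomposable $B_x=B_x^J\in\mathcal P_J$ with character in $m_x+\sum_{y<x}\mathbb N[v^{\pm1}]m_y$. Its character is bar-invariant. Every indecomposable object is a shift of exactly one $B_x$. In particular, objects of $\mathcal P_J$ are determined by their characters.*
2. *If $P\in\mathcal P_J$ and $P'$ is flagged, then $\operatorname{Hom}(P,P')$ is free over $R$ of graded rank $(\overline{\operatorname{ch}P},\operatorname{ch}P')$.*

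*Proof.* We have $\operatorname{Hom}(R_e,P')=P'_{[e]}$, and both $\Theta_s$ and $b_s$ are self-adjoint. So for a Bott–Samelson object $P$ we obtain an identity of Hilbert series:
$$\operatorname{Hilb}\operatorname{Hom}(P,P')=(\operatorname{ch}P,\operatorname{ch}P')\operatorname{Hilb}R.\tag{3.3}$$
The right side is additive in $P'$. By left exactness, for each initial segment $Z$,
$$\operatorname{Hom}(P,P')\to\operatorname{Hom}(P,P'/\Gamma_ZP')\quad\text{is surjective.}\tag{3.4}$$
This property passes to all $P\in\mathcal P_J$.

*Classification.* The Bott–Samelson object of a reduced word for $x$ has character $m_x$ plus lower terms. Let $B_x$ be its unique indecomposable summand whose support contains $x$. Then $B_x^\vee\cong B_x$.

Let $P$ be indecomposable, with $x$ maximal in its support. For a suitable $n$ there are degree $0$ maps
$$B_x(n)_{[x]}\to P_{[x]}\to B_x(n)_{[x]}$$
whose composite is the identity. Use an ordering for both objects that ends in $x$. By (3.4), the maps lift to $B_x(n)\to P\to B_x(n)$. The composite is not nilpotent, so it is invertible, and $P\cong B_x(n)$.

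By triangularity, the shifted Bott–Samelson objects span the Grothendieck group. Hence $\operatorname{ch}P^\vee=\overline{\operatorname{ch}P}$ for all $P\in\mathcal P_J$. This proves (1).

*The Hom formula.* Put $\gamma_x=\prod_{tx<x}\alpha_t$, which has degree $2\ell(x)$. Let $p$ be supported on an initial segment ending in $x$. By (L), we have $\pi_xp\in P_{(t)}$ if $tx\ge x$, and $\alpha_t\pi_xp\in P_{(t)}$ if $tx<x$. So
$$\gamma_xP_{[x]}\subset\Gamma_{\{x\}}P .$$
Now $\operatorname{Hom}(P,R_x)=\Gamma_{\{x\}}P^\vee$. For Bott–Samelson $P$, self-duality and (3.3) show that both sides of the inclusion have the same Hilbert series. So it is an equality for such $P$, and hence for all $P\in\mathcal P_J$.

Applied to $P^\vee$, this equality proves (2) for $P'=R_x$. The general case follows from (3.4). ∎

## 4. Bimodules over nil-Hecke algebras

**Lemma 4.1.** *Let $K$ be finitary and let $s_1\cdots s_n$ be a reduced word for its longest element $w_K$. Then $\partial_{s_1}\cdots\partial_{s_n}\in k^\times\partial_K$. Moreover $N_K=\operatorname{End}_{R^K}(R)$, and as an $R$-bimodule this is a Soergel bimodule.*

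*Proof.* Write $\partial_{s_1}\cdots\partial_{s_n}=\sum_{w\in W_K}q_ww$. Each $q_w$ has degree $-2n$, its denominator involves only roots of $W_K$, and $q_{w_K}\neq0$.

Let $B\in\mathcal P_\emptyset$ be the Bott–Samelson bimodule of the word, and put $\xi=1\otimes\dots\otimes1$. By (3.2),
$$\langle\xi f,\xi g\rangle=\partial_{s_1}\cdots\partial_{s_n}(fg).\tag{4.1}$$
Distinct automorphisms are linearly independent, so $q_w=\langle\pi_w\xi,\xi\rangle$. By (L), both $\alpha_tq_w$ and $q_w+q_{tw}$ lie in $R_{(t)}$. Hence $\Delta_Kq_w$ is a constant, and $q_{tw}=-q_w$ for $t\in T\cap W_K$. This proves the first claim.

By admissibility, $f\otimes g\mapsto f\partial_Kg$ identifies a shift of $R\otimes_{R^K}R$ with $\operatorname{End}_{R^K}(R)$. The latter therefore equals $N_K$.

The form $\langle f\otimes g,f'\otimes g'\rangle=ff'\partial_K(gg')$ on $R\otimes_{R^K}R(n)$ is perfect. By (4.1), the bimodule map to $B$ given by $1\otimes1\mapsto\xi$ preserves forms up to a nonzero scalar. So a multiple of its adjoint is a bimodule retraction. ∎

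Thus the $\partial_s$ satisfy the braid relations up to scalars. Define $\partial_w$ by choosing a reduced word for $w$. We also have $\partial_s^2=0$ and $\partial_sf=\partial_s(f)+s(f)\partial_s$. These relations and triangularity show that $(\partial_w)_{w\in W_I}$ is both a left and a right $R$-basis of $N_I$, for every $I$.

### 4.1. Comparison with the one-sided category

Let $\widetilde{\mathcal P}_J$ be the category of graded $(R,N_J)$-bimodules that are summands of $B\otimes_RN_J$ for some Soergel bimodule $B$.

For $M\in\widetilde{\mathcal P}_J$ we have $Q\otimes_RM=\bigoplus_{w\in W}M^w$, where $mf=w(f)m$ on $M^w$. The right action extends to $Q\rtimes W_J$, and $M^wu=M^{wu}$ for $u\in W_J$. So for any left $N_J$-module $E$,
$$Q\otimes_RM\otimes_{N_J}E=\bigoplus_{x\in X_J}M^x\otimes_RE.\tag{4.2}$$
Here each $x$ may be replaced by any representative of its coset. Taking $E=R$ defines a functor
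$$\Phi:\widetilde{\mathcal P}_J\to\mathcal P_J,\qquad \Phi M=M\otimes_{N_J}R .$$

**Proposition 4.2.** *The functor $\Phi$ is an equivalence.*

*Proof.* Idempotents split in both categories, so it suffices to show that $\Phi$ is bijective on $\operatorname{Hom}(M,M')$. The functor commutes with $\Theta_s$ and its adjunction maps. We may therefore assume $M=N_J$ and $M'=B\otimes_RN_J$.

Evaluation at $1$ identifies $\operatorname{Hom}(N_J,M')$ with the set of elements of $M'$ of the form
$$\beta=\sum_{w\in W_J}\beta_w\otimes w^{-1},\qquad\beta_w\in B^w .$$
The functor $\Phi$ sends $\beta$ to $\sum\beta_w$, so it is injective on morphisms.

For surjectivity, assume $\sum_{w\in W_J}\beta_w\in B$. We must show that $\beta\in M'$. As $M'$ is left $R$-free, it suffices to show $\beta\in M'_{(t)}$ for each $t$. We use (L) for $B\in\mathcal P_\emptyset$.

If $t\notin W_J$, then $tw\notin W_J$ for all $w\in W_J$, so each $\beta_w$ lies in $B_{(t)}$. If $t\in W_J$, then $\alpha_t^{-1}(1-t)\in N_J$, and
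$$\beta_w\otimes w^{-1}+\beta_{tw}\otimes w^{-1}t=(\beta_w+\beta_{tw})\otimes w^{-1}t+\alpha_t\beta_w\otimes w^{-1}\alpha_t^{-1}(1-t).$$
Both terms on the right lie in $M'_{(t)}$. ∎

**Lemma 4.3.** *As an $(R,N_J)$-bimodule, every object of ${}^I\mathcal S^J$ lies in $\widetilde{\mathcal P}_J$.*

*Proof.* The property is preserved by tensor products and is clear for generators of the first kind. Let $I\subset J$ have finite index. Comparing bases gives $N_J=N_{J_f}\otimes_{N_{I_f}}N_I$.

The algebra $N_{I_f}$ is a graded matrix algebra over $R^{I_f}\subset R$. Hence the multiplication map $N_{I_f}\otimes_RN_{I_f}\to N_{I_f}$ splits as a map of graded $N_{I_f}$-bimodules. So $N_J$ is a summand of $N_{J_f}\otimes_RN_I$, and Lemma 4.1 applies. ∎

For $M\in{}^I\mathcal S^J$ we now define $\operatorname{ch}M=\operatorname{ch}\Phi M$. The object $\Phi M$ is a left $N_I$-module, with $w\pi_xw^{-1}=\pi_{wx}$ for $w\in W_I$. An $R$-linear map between torsion-free $N_I$-modules is $N_I$-linear exactly when it commutes with $W_I$. So Proposition 4.2 gives
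$$\operatorname{Hom}(M,M')=\operatorname{Hom}(\Phi M,\Phi M')^{W_I}.\tag{4.3}$$

**Lemma 4.4.** *If $I$ is admissible and $M,M'\in{}^I\mathcal S^J$, then $U=\operatorname{Hom}(\Phi M,\Phi M')$ has a homogeneous $R$-basis of $W_I$-invariants.*

*Proof.* The module $U$ is graded free, so it suffices to show that invariants generate it. We may then assume that $M$ and $M'$ are tensor products of generators. For any subset $I$, let $\mathbb F_I$ be the fraction field of $\operatorname{Sym}(V^{W_{I_\infty}})$. It is stable under $W_I$ and contains the roots of $W_{I_f}$.

*Step 1.* We claim, without assuming admissibility, that $\Phi M$ has a homogeneous basis fixed by $W_{I_\infty}$ whose $\mathbb F_I$-span is stable under $W_I$ and all $\pi_x$. This is clear for $\Phi N_J=R$. We add generators on the left one at a time.

A generator of the first kind restricts the action to a subset $I'\subset I$. This preserves the claim, because $I'_\infty\subset I_\infty$ and $\mathbb F_I\subset\mathbb F_{I'}$.

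A generator of the second kind replaces $E=\Phi M$ by $N_{I'}\otimes_{N_I}E$, where $I\subset I'$ and $I'_\infty=I_\infty$. Let $(\epsilon_i)$ be the given basis of $E$, and let $E_0$ be its $\mathbb F_I$-span. Let $w$ run over the minimal representatives of $W_{I'}/W_I$, which lie in $W_{I'_f}$.

By triangularity, the elements $\partial_w\otimes\epsilon_i$ form an $R$-basis. They are fixed by $W_{I_\infty}$, which commutes with $\partial_w$. They lie in $\bigoplus_ww\otimes E_0$, and they span it over $\mathbb F_I$ by a dimension count. This space is stable under $W_{I'}$. It is also stable under the projectors, because
$$\pi_x(w\otimes\epsilon)=w\otimes\pi_{w^{-1}x}\epsilon.\tag{4.4}$$
This proves the claim.

*Step 2.* In these bases, $U$ is the set of matrices over $R$ that solve a linear system with coefficients in $\operatorname{Sym}(V^{W_{I_\infty}})$. The ring $R$ is free over this subring. So $U$ is generated by solutions over the subring, and these are $W_{I_\infty}$-invariant.

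*Step 3.* Each $s\in I$ acts trivially modulo $\alpha_s$ on $\Phi M$ and on $\Phi M'$. Hence $(1-s)U\subset\alpha_sU$, and $U$ is an $N_I$-module. Admissibility gives $\sum_if_i\partial_{I_f}g_i=1$ in $N_I$. If $\varphi\in U$ is $W_{I_\infty}$-invariant, then
$$\varphi=\sum_if_i\,\partial_{I_f}(g_i\varphi),$$
and each $\partial_{I_f}(g_i\varphi)$ is $W_I$-invariant. ∎

### 4.2. Proof of Theorem A

Part (3) follows from Theorem 3.3, (4.3) and Lemma 4.4. In particular, degree $0$ morphism spaces are finite-dimensional, so the category is Krull–Schmidt.

Let $R_+$ be the ideal of $R$ generated by $V$. By Lemma 4.4, every morphism $\Phi M\to\Phi M'$ is congruent modulo $R_+\operatorname{Hom}(\Phi M,\Phi M')$ to the image of a bimodule morphism. This has two consequences.

- If $\Phi M\cong\Phi M'$, then $M\cong M'$, by Nakayama's lemma and (4.3).
- If $M$ is indecomposable, then so is $\Phi M$. Indeed, the local ring $\operatorname{End}^0(M)$ surjects onto $(\operatorname{End}\Phi M/R_+\operatorname{End}\Phi M)^0$. The latter is the quotient of $\operatorname{End}^0(\Phi M)$ by a nilpotent ideal.

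So an indecomposable $M$ is determined by $\Phi M\cong B_x(n)$. Its support is $W_I$-stable, so $x$ is $I$-maximal.

Conversely, let $x$ be $I$-maximal and put $A=I_\infty$. By Lemma 2.1, $A\subset J$ and $x$ has a reduced word $s_1\cdots s_n$ in $A^\perp$. Then
$$M=N_I\otimes_{N_A}N_{A\cup\{s_1\}}\otimes_{N_A}\cdots\otimes_{N_A}N_{A\cup\{s_n\}}\otimes_{N_A}N_J$$
lies in ${}^I\mathcal S^J$. By (4.4), the support of $\Phi M$ is $W_I\{1,s_1\}\cdots\{1,s_n\}e$. This set contains $x$, and by (X3) all its elements are at most $x$. So some indecomposable summand of $M$ maps to a shift of $B_x$. This proves (1).

Next we show that $\operatorname{ch}M\in{}^I\mathcal H^J$. Let $s\in I$. The operator $s$ identifies ${}^s(\Phi M)^{sx}$ with $(\Phi M)^x$. Consider the $R$-linear map
$$\Theta_s\Phi M\to\Phi M(1)\oplus\Phi M(-1),\qquad f\otimes p\mapsto(fp,\,f\partial_sp).$$
By (3.1), it commutes with the projectors. It is bijective, because $\Phi M$ is the direct sum of its $s$-invariants and $\alpha_s$ times its $s$-invariants. Hence $b_s\operatorname{ch}M=(v+v^{-1})\operatorname{ch}M$.

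By Lemma 2.2 and unitriangularity, the characters of the ${}^IB_x^J$ now form a basis of ${}^I\mathcal H^J$.

For multiplicativity, fix $M'\in{}^J\mathcal S^K$. Both $\operatorname{ch}(M\otimes_{N_J}M')$ and $\operatorname{ch}M*\operatorname{ch}M'$ are linear functions of the class of $M\in\widetilde{\mathcal P}_J$. On $M=\Theta_{s_1}\cdots\Theta_{s_n}N_J$ both equal $b_{s_1}\cdots b_{s_n}\operatorname{ch}M'$. These classes span the Grothendieck group over $\mathbb Z[v^{\pm1}]$, which proves (2).

Finally, every generator in ${}^I\mathcal S^J$ satisfies $I_\infty\subset J_\infty$. So a product of generators between finitary subsets involves only finitary subsets. For these, Lemma 4.1 gives the Morita equivalences
$$B\mapsto R\otimes_{R^I}B\otimes_{R^J}\operatorname{Hom}_{R^J}(R,R^J),$$
which are compatible with tensor products.

For $I\subset J$, they send the $(R^I,R^J)$-bimodule $R^I$ to $N_J$. They send the $(R^J,R^I)$-bimodule $R^I$ to a shift of $N_J$, because left multiplication by $\partial_{w_Jw_I}$ identifies the right $N_I$-modules $\partial_IR$ and $\partial_JR$ up to shift. Thus Williamson's generators correspond to ours. ∎

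## 5. Hodge theory

From now on $V=V_{\mathbb R}$.

### 5.1. Linear algebra

Let $Y$ be a finite-dimensional graded real vector space with a nondegenerate symmetric form of degree $0$. Let $\eta$ be a self-adjoint operator of degree $2$.

*Hard Lefschetz* means that $\eta^i:Y^{-i}\to Y^i$ is bijective for all $i\ge0$. An element $a\in Y^{-i}$ is *primitive* if $\eta^{i+1}a=0$. We say that $(Y,\eta)$ satisfies $\mathrm{HR}(r)$ if hard Lefschetz holds, all degrees of $Y$ are congruent to $r$ modulo $2$, and
$$(-1)^{(r-i)/2}\langle a,\eta^ia\rangle>0$$
for every $i\ge0$ and every nonzero primitive $a\in Y^{-i}$.

We use the following standard facts; compare [EW1, §2].

- $\mathrm{HR}(r)$ is an open condition on the form and the operator.
- It passes to orthogonal sums and to $\eta$-stable orthogonal summands.
- A tensor product of spaces satisfying $\mathrm{HR}(r)$ and $\mathrm{HR}(r')$ satisfies $\mathrm{HR}(r+r')$.
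- In a connected continuous family satisfying hard Lefschetz, $\mathrm{HR}(r)$ at one point implies $\mathrm{HR}(r)$ at all points.

### 5.2. The inductive hypothesis

For each $J$ fix a $J$-ample $\rho$. It is central in $N_J$. Right multiplication by $\rho$ induces the operator
$$L=\sum_x(x\rho)\,\pi_x$$
on every object of $\mathcal P_J$. It commutes with all morphisms and is self-adjoint for all forms. Also $\Theta_s(L)=L$.

Define natural morphisms of degree $1$ by
$$\mu:\Theta_sP\to P,\quad f\otimes p\mapsto fp,\qquad\qquad u:P\to\Theta_sP,\quad p\mapsto\tfrac12(\alpha_s\otimes p+1\otimes\alpha_sp).$$
Direct calculation gives, for $\lambda\in V$ and any morphism $\varphi$,
$$\mu^*=u,\qquad\mu u=\alpha_s,\qquad\Theta_s(\varphi)^*=\Theta_s(\varphi^*),\qquad\Theta_s(\lambda)=s(\lambda)+\alpha_s^\vee(\lambda)\,u\mu.\tag{5.1}$$
Stars denote adjoints, and an element of $V$ denotes left multiplication by that element.

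Write $\overline P=P/R_+P$. Call $x\in X_J$ *settled* if $\operatorname{ch}B_x=c_x$ and $B_x$ has a form for which $(\overline{B_x},L)$ satisfies $\mathrm{HR}(\ell(x))$. For settled $x$ and $y$, Theorem 3.3 gives
$$\operatorname{Hom}^{<0}(B_x,B_y)=0,\qquad\operatorname{Hom}^0(B_x,B_y)=\delta_{xy}\mathbb R.\tag{5.2}$$
So the form on $B_x$ is unique up to a positive scalar. We fix it.

An object with a form is *polarized of weight $r$* if it is an orthogonal sum of unshifted objects $B_y$, where each $y$ is settled, $\ell(y)\equiv r\pmod 2$, and $B_y$ carries $(-1)^{(r-\ell(y))/2}$ times its fixed form.

Call $J$ *$n$-good* if both of the following hold:

- every $x\in X_J$ with $\ell(x)\le n$ is settled;
- $\Theta_sB_x$ is polarized of weight $\ell(x)+1$ whenever $\ell(x)<n$ and $sx>x$.

Call $J$ *good* if it is $n$-good for all $n$. Every $J$ is $0$-good. The subset $S$ is good, because $X_S$ is a point.

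**Lemma 5.1.** *Let $y$ be settled and $sy\le y$. There is a morphism $\sigma:B_y\to\Theta_sB_y$ of degree $-1$ such that $\Theta_sB_y=\sigma B_y\oplus uB_y$ and*
$$\mu\sigma=1,\qquad\sigma^*u=1,\qquad\sigma^*\sigma=0,\qquad 1=\sigma\mu+(u-\alpha_s\sigma)\sigma^* .$$

*Proof.* By Lemma 2.2 and Theorem 3.3, $\Theta_sB_y\cong B_y(1)\oplus B_y(-1)$. The restriction of the surjection $\mu$ to $B_y(1)$ is a scalar. This scalar is nonzero, since otherwise the lowest degree of $B_y$ would be missed. This gives $\sigma$ with $\mu\sigma=1$.

Taking adjoints gives $\sigma^*u=1$. We have $\sigma^*\sigma=0$ by (5.2). So the composite of $(\sigma,u)$ with $(\mu,\sigma^*)$ is unitriangular. Comparing ranks gives the direct sum decomposition. The last identity is checked on the images of $\sigma$ and $u$. ∎

### 5.3. Multiplicity spaces

Let $K$ be good and $z\in X_K$. For $\varphi\in\operatorname{End}(B_z)$, let $[\varphi]\in\mathbb R$ be its component of degree $0$. For $P\in\mathcal P_K$ define
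$$H_z(P)=\operatorname{Hom}(B_z,P)\big/\{\varphi:[\psi\varphi]=0\text{ for all }\psi\in\operatorname{Hom}(P,B_z)\},$$
and put $H=\bigoplus_zH_z$.

By (5.2), $P\cong\bigoplus_zH_z(P)\otimes B_z$. In such decompositions, a morphism is a matrix with entries in the spaces $\operatorname{Hom}(B_y,B_z)$, and $H$ discards the entries of positive degree. In particular, $H$ kills multiplication by $R_+$.

A form on $P$ induces the nondegenerate symmetric form $[\varphi^*\psi]$ on $H_z(P)$, compatibly with adjoints. For a self-adjoint $\eta\in\operatorname{End}^2(P)$, say that $(P,\eta)$ satisfies $\mathrm{RHR}(r)$ if $(H_z(P),\eta)$ satisfies $\mathrm{HR}(r-\ell(z))$ for every $z$.

**Lemma 5.2.** *Let $K$ be good, $P\in\mathcal P_K$ and $s\in S$.*

1. *If $(P,\eta)$ satisfies $\mathrm{RHR}(r)$, then $(\Theta_sP,\Theta_s(\eta)+\zeta u\mu)$ satisfies $\mathrm{RHR}(r+1)$ for all sufficiently large real $\zeta$.*
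2. *Let $\varphi:P\to P'$ be homogeneous, with $H(\varphi)$ injective in negative degrees. Then $H(\Theta_s\varphi)$ and $H(\mu)$ are jointly injective on the negative degrees of $H(\Theta_sP)$.*

*Proof.* If $sy>y$, then $\Theta_sB_y$ is polarized, so $H(\Theta_sB_y)$ lies in degree $0$. If $sy\le y$, then $H(\Theta_sB_y)=H_y(\Theta_sB_y)$ has the basis $\sigma,u$ in degrees $-1,1$, with $u\mu\sigma=u$ and $[\sigma^*u]=1$. In both cases $(\Theta_sB_y,u\mu)$ satisfies $\mathrm{RHR}(\ell(y)+1)$.

(1) Choose a decomposition $P=\bigoplus_yH_y(P)\otimes B_y$. For $\varepsilon>0$, let $g_\varepsilon$ act by $\varepsilon^i$ on $H_y^i(P)\otimes B_y$. Put
$$\eta_\varepsilon=\varepsilon^2g_\varepsilon^{-1}\eta g_\varepsilon,\qquad\langle\,,\rangle_\varepsilon=\langle g_\varepsilon\cdot,g_\varepsilon\cdot\rangle .$$
These substitutions multiply each matrix entry of degree $j$, of the operator or of the form, by $\varepsilon^j$. By (5.2), both have limits as $\varepsilon\to0$, in which only the entries of degree $0$ remain.

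Give $H_z(\Theta_sP)$ the form induced by $\langle\,,\rangle_\varepsilon$ and the operator $\Theta_s(\eta_\varepsilon)+u\mu$. In the limit it becomes the orthogonal sum
$$\bigoplus_y\,(H_y(P),\eta)\otimes(H_z(\Theta_sB_y),u\mu).$$
This satisfies $\mathrm{HR}(r+1-\ell(z))$, so the same holds for small $\varepsilon$.

Now transport the structure along $\Theta_s(g_\varepsilon)$, which commutes with $u\mu$. We obtain the original form and the operator $\varepsilon^2(\Theta_s(\eta)+\varepsilon^{-2}u\mu)$. This proves (1).

(2) Let $P_-=\bigoplus_yH_y^{<0}(P)\otimes B_y$. By hypothesis there is a homogeneous $\psi:P'\to P_-$ with $H(\psi\varphi|_{P_-})=1$. Then $\psi\varphi|_{P_-}$ is unitriangular, so after changing $\psi$ it is the identity. Thus $P=P_-\oplus P_+$, where $P_+=\ker\psi\varphi$, and $H(P_+)$ has no negative degrees.

An element killed by $H(\Theta_s\varphi)$ lies in $H(\Theta_sP_+)$. The negative part of this space is $\bigoplus_{sy\le y}H_y^0(P_+)\otimes\sigma$. On it $H(\mu)$ is injective, since $\mu\sigma=1$. ∎

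### 5.4. Convolution

Let $J$ be $n$-good, let $K$ be good, and let $y_0\in X_K$ be $J$-maximal. Put $E=\Phi({}^JB^K_{y_0})$. This is $B^K_{y_0}$ with an action of $N_J$. By Proposition 4.2, the rule
$$F(\Phi M)=M\otimes_{N_J}E$$
defines an $R$-linear functor $F:\mathcal P_J\to\mathcal P_K$. It commutes with $\Theta_s$, $u$ and $\mu$. We call such an $F$ a *convolution functor*. For $K=S$ we have $E=R$ and $HF(P)=\overline P$.

The form on $E$ is $W_J$-equivariant. Indeed, for $s\in J$ the form $s\langle s\cdot,s\cdot\rangle$ is a scalar multiple of it by (5.2), and the two agree modulo $R_+$.

Given a form on $P$, use (4.2) to define a form on $Q\otimes_RF(P)=\bigoplus_xP^x\otimes E$. The summands are orthogonal, and
$$\langle p\otimes a,p'\otimes a'\rangle=\langle p,p'\rangle\,x(\langle a,a'\rangle)\qquad(p,p'\in P^x).$$
By equivariance, this does not depend on the coset representatives. Clearly $F(\varphi^*)=F(\varphi)^*$. The description following (3.2) shows that $F(\Theta_sP)=\Theta_sF(P)$ is an isometry.

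Every object with a form to which we apply $F$ is obtained from $R_e$ by applying functors $\Theta_s$, rescaling forms, and taking orthogonal sums and summands. So for these objects the form on $F(P)$ is $R$-valued and perfect.

We use the same letter for a morphism and for its images under $F$ and $HF$.

### 5.5. Factoring the Lefschetz operator

Continue to assume that $J$ is $n$-good. A *factorization* for $x$, where $\ell(x)\le n$, is a morphism $d:B_x\to C$ of degree $1$ such that:

- $C$ is polarized of weight $\ell(x)-1$, and its summands $B_y$ have $\ell(y)<\ell(x)$;
- $d^*d=L-x\rho$;
- $HF(d)$ is injective in negative degrees, for every convolution functor $F$.

Suppose that $d$ is a factorization for $x$ and that $sx>x$. Write $C=C_+\oplus C_-$, where the summands $B_y$ of $C_+$ have $sy>y$ and those of $C_-$ have $sy\le y$. Let $d_\pm$ be the components of $d$, and put $D_\pm=\Theta_s(d_\pm)$.

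By (X1), $\kappa=\alpha_s^\vee(x\rho)$ is positive. Applying $\Theta_s$ to $d^*d=L-x\rho$ and using (5.1), we obtain on $\Theta_sB_x$
$$L-sx\rho=D_+^*D_++D_-^*D_-+\kappa\,\mu^*\mu.\tag{5.3}$$
Lemma 5.1, applied to each summand, gives $\sigma:C_-\to\Theta_sC_-$. Put
$$q=\sigma^*D_-:\Theta_sB_x\to C_-,$$
a morphism of degree $0$. Since $\mu D_-=d_-\mu$, that lemma gives
$$D_-=\sigma d_-\mu+(u-\alpha_s\sigma)q.\tag{5.4}$$
By Lemma 5.2(2) and (5.4),
$$D_+,\ \mu\text{ and }q\text{ are jointly injective on the negative degrees of }HF(\Theta_sB_x).\tag{5.5}$$

**Lemma 5.3.** *Every element of length at most $n$ has a factorization.*

*Proof.* For $x=e$ take $C=0$. Here $L=\rho$, and $HF(R_e)=H(E)$ lies in degree $0$.

Suppose that $x$ has a factorization, $\ell(x)<n$ and $sx>x$. Then $B_{sx}$ is an orthogonal summand of $\Theta_sB_x$. Define
$$d'=(D_+,\sqrt\kappa\,\mu)|_{B_{sx}}:B_{sx}\to\Theta_sC_+\oplus B_x .$$
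The target is polarized of weight $\ell(x)$, and its summands have length at most $\ell(x)$.

By (5.2), $q$ vanishes on $B_{sx}$. So (5.5) gives the required injectivity. By (5.4), the restriction of $D_-$ to $B_{sx}$ factors through $\sigma$. As $\sigma^*\sigma=0$, equation (5.3) gives $d'^*d'=L-sx\rho$. ∎

**Proposition 5.4.** *Let $J$ be $n$-good, let $F$ be a convolution functor, and let $\ell(x)\le n$. Put $r=\ell(x)+\ell(y_0)$.*

1. *The pair $(FB_x,L)$ satisfies $\mathrm{RHR}(r)$.*
2. *If $sx>x$, then $F\Theta_sB_x$ with the operator $L_\zeta=L+\zeta u\mu$ satisfies $\mathrm{RHR}(r+1)$ for all $\zeta\ge0$.*

*Proof.* We use induction on $\ell(x)$. Statement (1) is clear for $x=e$. Otherwise choose $s'$ with $s'x<x$. Then $B_x$ is an $L$-stable orthogonal summand of $\Theta_{s'}B_{s'x}$, so (1) follows from (2) for $s'x$ with $\zeta=0$.

By Lemma 5.2(1), statement (2) holds for large $\zeta$. It therefore suffices to prove hard Lefschetz for all $\zeta\ge0$. Fix $z\in X_K$ and write $\widehat P=H_zF(P)$. Choose a factorization for $x$.

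The following three spaces all satisfy $\mathrm{HR}(r-\ell(z))$:

- $(\widehat{B_x},L)$, by (1);
- $(\widehat{\Theta_sC_+},L_\zeta)$ for $\zeta\ge0$, by induction;
- $(\widehat{\Theta_sC_-},L_\zeta)$ for $\zeta>0$.

For the third, note that $(\widehat{C_-},L)$ satisfies $\mathrm{HR}(r-1-\ell(z))$ by induction. Also $u^*u=\mu u=\alpha_s$ acts by zero on $\widehat{C_-}$. So Lemma 5.1 identifies $\widehat{\Theta_sC_-}$ with the tensor product of $\widehat{C_-}$ and the plane with basis $\sigma,u$. On this plane $\langle\sigma,u\rangle=1$ and the operator is $\sigma\mapsto\zeta u$. The plane satisfies $\mathrm{HR}(1)$ when $\zeta>0$.

Now let $i\geq 1$, and let $a\in\widehat{\Theta_sB_x}$ have degree $-i$ and satisfy $L_\zeta^ia=0$. We show that $a=0$.

The maps $D_\pm$ commute with $L_\zeta$, and $\mu L_\zeta=L\mu$ on these spaces. So $D_+a$, $D_-a$ and $\mu a$ are primitive of degree $-(i-1)$. By (5.3),
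$$0=\langle a,L_\zeta^ia\rangle=\langle D_+a,L_\zeta^{i-1}D_+a\rangle+\langle D_-a,L_\zeta^{i-1}D_-a\rangle+(\kappa+\zeta)\langle\mu a,L^{i-1}\mu a\rangle .$$

If $\zeta>0$, the three terms are values of definite forms of the same sign. So $D_+a$, $D_-a$ and $\mu a$ vanish. Then $qa=0$ as well, and $a=0$ by (5.5).

If $\zeta=0$, then $qa\in\widehat{C_-}$ has degree $-i$ and is killed by $L^i$. So $qa=0$ by hard Lefschetz for $\widehat{C_-}$. By (5.4), $D_-a$ lies in the image of $\sigma$. The middle term therefore vanishes, because $\sigma^*\sigma=0$. The other two terms are values of definite forms of the same sign, so $D_+a$ and $\mu a$ vanish. Again $a=0$ by (5.5).

Degrees $-i$ and $i$ have equal dimension, so hard Lefschetz follows. ∎

### 5.6. Closing the induction

**Proposition 5.5.** *If $J$ is $n$-good, then it is $(n+1)$-good.*

*Proof.* Let $\ell(x)=n$ and $sx>x$, and put $P=\Theta_sB_x$. Proposition 5.4 with $K=S$ shows that $(\overline P,L)$ satisfies $\mathrm{HR}(n+1)$.

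The element $\operatorname{ch}P=b_sc_x$ is bar-invariant and lies in $\sum_y\mathbb Z[v]m_y$. Hence
$$\operatorname{ch}P=c_{sx}+\sum_{y<sx}n_yc_y,\qquad n_y\in\mathbb Z.\tag{5.6}$$
Each $y<sx$ is settled, and Theorem 3.3 gives $\dim\operatorname{Hom}^0(B_y,P)=n_y$.

Let $0\ne\varphi\in\operatorname{Hom}^0(B_y,P)$. The lowest degree of $B_y$ is $-\ell(y)$. It is spanned by an element $\beta$ whose image generates $(B_y)_{[y]}$. We claim that $\varphi\beta$ is nonzero in $\overline P$.

The map $\varphi$ takes values in $\Gamma_{\le y}P$. By Theorem 3.3, the graded rank of $\operatorname{Hom}(B_y,\Gamma_{<y}P)$ lies in $v\mathbb Z[v]$. So $\varphi$ does not take values in $\Gamma_{<y}P$, and $\varphi\beta$ has nonzero image in $P_{[y]}$. That module vanishes below degree $-\ell(y)$, so this image is nonzero modulo $R_+$. Since $\Gamma_{\le y}P$ is an $R$-module summand of $P$, the claim follows.

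The class of $\varphi\beta$ is primitive, since that of $\beta$ is. Also $\varphi^*\varphi$ is a scalar, and
$$\langle\varphi\beta,L^{\ell(y)}\varphi\beta\rangle=(\varphi^*\varphi)\,\langle\beta,L^{\ell(y)}\beta\rangle .$$
The last factor is positive. So $\ell(y)\equiv n+1\pmod 2$, and the symmetric form $\varphi^*\psi$ on $\operatorname{Hom}^0(B_y,P)$ is definite of sign $(-1)^{(n+1-\ell(y))/2}$.

Choose orthonormal bases, up to this sign, for all $y<sx$. Images belonging to different $y$ are orthogonal by (5.2). We obtain an orthogonal summand $\bigoplus_yB_y^{\oplus n_y}$ of $P$ that is polarized of weight $n+1$.

Its orthogonal complement has character $c_{sx}$. By Theorem 3.3, the complement has only scalar endomorphisms of degree $0$, so it is $B_{sx}$. It inherits $\mathrm{HR}(n+1)$ from $\overline P$. Thus $sx$ is settled and $P$ is polarized of weight $n+1$. Every element of length $n+1$ arises as such an $sx$. ∎

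**Proof of Theorem B.** By Proposition 5.5, every subset of $S$ is good. Since $\Phi({}^IB_x^J)=B_x^J$, this proves (1).

Proposition 5.4 now applies to every $K$. Take $y_0=y$. Then
$$FB_x^J=\Phi({}^IB^J_x\otimes_{N_J}{}^JB_y^K),$$
and $L$ is multiplication by $\rho$ between the factors. As $\Phi({}^IB_z^K)=B_z^K$, the multiplicity space $H_z$ in the theorem is $H_z(FB_x^J)$. It satisfies $\mathrm{HR}(\ell(x)+\ell(y)-\ell(z))$ by Proposition 5.4(1). ∎

## 6. Proof of Corollary C

(1) By Theorem B, $m_{y,x}=v^{\ell(y)}\operatorname{grk}(B_x)_{[y]}$, which has nonnegative coefficients. Deodhar's normalization is $P^{J,-1}_{y,x}(v^{-2})=v^{\ell(y)-\ell(x)}m_{y,x}$.

(2) By Theorems A and B, the coefficient of $c_z$ in $c_x*c_y$ is the graded dimension of $H_z$. By hard Lefschetz, this is a sum of quantum integers.

(3) For $y\le x$, the polynomial $m_{y,x}$ is monic of degree $\ell(x)-\ell(y)$. This follows by induction from (1.1), (X3) and (5.6), since the terms $n_yc_y$ in (5.6) contribute only lower degrees.

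Put $n=\ell(x)$, and let $G_i\subset\overline{B_x}$ be the image of $\Gamma_{\{\ell\le i\}}B_x$. By Lemma 3.1,
$$G_i/G_{i-1}=\bigoplus_{\ell(y)=i}\overline{(B_x)_{[y]}} .$$
The operator $L$ acts by zero on this quotient, so $LG_i\subset G_{i-1}$. The quotient has top degree $n-2i$, and its dimension in that degree is $a_i$. It follows that $\overline{B_x}^{\,n-2i}\subset G_i$, and that
$$Y_i=\overline{B_x}^{\,n-2i}\big/G_{i-1}^{\,n-2i}$$
has dimension $a_i$.

If $i\le j\le n-i$, hard Lefschetz shows that $L^{j-i}:\overline{B_x}^{\,n-2j}\to\overline{B_x}^{\,n-2i}$ is surjective. It induces a surjection $Y_j\to Y_i$, so $a_i\le a_j$. ∎
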